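# Convergence to Equilibrium and Shocks for Asymmetric Exclusion in Higher Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Asymmetric exclusion processes on $\mathbb Z^d$, $d\ge2$, are considered. For every finite range kernel with non-zero mean, the process is shown to converge to the Bernoulli measure $\nu_\rho$ from every configuration that has density $\rho$ on parabolic boxes along the drift. For kernels that are asymmetric along one axis only, it is deduced that every extremal invariant measure is either Bernoulli or a shock joining two densities $\rho$ and $1-\rho$. The proofs rest on weighted $L^1$-estimates and a De Giorgi iteration.

## 1 Introduction

This article concerns the exclusion process on $\{0,1\}^{\mathbb Z^d}$, $d\ge2$, with generator
$$LF(\eta)=\sum_{x,y}p(y-x)\,\eta(x)(1-\eta(y))\,[F(\eta^{xy})-F(\eta)]\tag{1.1}$$
and semigroup $P_t$, where $p$ has finite range and non-zero mean. The Bernoulli measures $\nu_\rho$ are invariant, and a basic problem is to find the configurations they attract. We prove (Theorem 3.1 and Corollary 3.2) that
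$$\eta\ \text{has density }\rho\quad\Longrightarrow\quad\delta_\eta P_t\to\nu_\rho\ \text{ as }t\to\infty .$$
Density is measured in boxes of length $T$ along the drift and width $\sqrt T$ across it. No randomness or translation invariance of the initial state is assumed. If $p$ is symmetric off one axis, we further show that an extremal invariant measure which is not Bernoulli is a shock between $\nu_\rho$ and $\nu_{1-\rho}$ (Theorem 3.4).

Our main estimate resembles, and Lemma 6.1 adapts, an idea of Dareiotis, Gess and Tsatsoulis [DGT19] for stochastic porous media equations. They compare solutions driven by the same noise in a weighted $L^1$-distance. The noise leaves this distance unaffected, and a weight solving $\Delta w=-1$ adds an absorption term to the contraction, which gives decay uniformly in the data.

On the relevant scales our process does not diffuse along the drift, so we let a solution generate the weight. Informally, consider $\partial_tu+\partial_1(u(1-u))=0$ on the line. Let $u\ge k$ be a solution, let $u'$ be the solution started from $u_0\vee(k+\varepsilon)$, and let $h(x_1)=\int_{-\infty}^{x_1}(u-k)$. Then
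$$\frac{d}{dt}\int h\,|u'-k-\varepsilon|=-\int(u-k)(u'-k-\varepsilon)(u'-u+\varepsilon)\le-\varepsilon^2\int(u-k-\varepsilon)^+ .$$
Hence $\int_0^\infty\|(u-k-\varepsilon)^+\|_{L^1}\,dt\le\varepsilon^{-2}\|u_0-k\|_{L^1}^2$. This bound is quadratic in the initial distance, so it can be iterated over increasing levels and decreasing scales. It uses only order and conservation of mass, which is why it can be transferred to the particle system. The transverse currents are controlled by entropy.

### 1.1 Comments on the literature

In one dimension, Mountford [Mo01] proved convergence from translation invariant ergodic measures, and Bahadoran and Mountford [BM06] proved it from any configuration with a density. In higher dimensions, the hydrodynamic limit and local equilibrium of Rezakhanlou [Re91] and Landim [La93] start from product measures. Bramson and Liggett [BL05] treat initial states that are homogeneous along hyperplanes or have the shape of a wedge. We know of no published higher-dimensional counterpart of the theorem of [BM06].

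Translation invariant stationary measures are mixtures of Bernoulli measures [Li85]. In one dimension, every other extremal invariant measure joins the densities $0$ and $1$ [BLM02]. For $d\ge2$, the study of the remaining invariant measures was begun in [BL05], under a product or a homogeneity assumption. Amir, Bahadoran, Busani and Saada [ABBS21] obtained a dichotomy between Bernoulli measures and shocks for finitely many lanes, and list the case of $\mathbb Z^d$ as open. Theorem 3.4 gives such a dichotomy in every dimension, without assumptions on the measure.

Several tools are borrowed. Interaction functionals like the one above are classical for conservation laws; see Golse and Perthame [GP13]. The iteration is De Giorgi's [DG57], which Silvestre [Si19] applied to conservation laws. The anisotropic scaling is that of [EVZ94]. The localisation of entropy follows Fritz [Fr90], cycle decompositions go back to Xu and Varadhan (see [Va95]), and the sequential coupling in Lemma 4.3 is Marton's [Ma86]. We also use Yau's logarithmic Sobolev inequality [Ya97], stated in (4.2).

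### 1.2 Organisation of the article

Section 2 contains the assumptions and Section 3 the results. Section 4 collects the basic estimates. Convergence is proved in Section 5, and the result on invariant measures in Section 6. Three technical proofs are deferred to the appendices.

### 1.3 Notation

We write $x=(x_1,x')$ and $f(u)=u(1-u)$. For an ordered pair $e=(x,y)$ we put $c_e=\eta(x)(1-\eta(y))$. The stochastic order is $\preceq$, and $\nu_\psi$ is the product measure with densities $\psi(x)$.

Constants $c,C$ depend on $p$, on a compact interval $\mathcal K\subset(0,1)$ containing the reference densities $k$, and on an upper bound for the radii of the boxes involved. The scale $T$ is always large.

## 2 Formulation

**Assumption 2.1.** The kernel $p\ge0$ has finite support, its support generates $\mathbb Z^d$ as a group, and $m=\sum_z zp(z)\neq0$.

After permuting and reflecting coordinates and rescaling time, we have $m=(1,m')$. The next assumption is needed only for Theorem 3.4. It covers the nearest neighbour process in a field along an axis.

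**Assumption 2.2.** $p(z)=p(-z)$ for all $z\notin\mathbb Ze_1$. In particular $m=e_1$.

We use the following facts from [Li85, Chapter VIII]. The process is Feller. When several copies are run with the same Poisson clocks, order is preserved and $\sum_x(\eta_t(x)-\xi_t(x))^+$ does not increase. The map $\eta(x)\mapsto1-\eta(-x)$ preserves the dynamics, so every statement about particles has a version for holes.

Put $\tilde x=(x_1,x'-\lfloor x_1m'\rfloor)$, a bijection of $\mathbb Z^d$. For a bounded box $Q\subset\mathbb R^d$, let
$$Q^T=\{x\in\mathbb Z^d:(\tilde x_1/T,\ \tilde x'/\sqrt T)\in Q\}.$$

**Definition 2.3.** Laws $\mu^n$ have *density at most $\rho$ at scales $T_n\to\infty$* if, for every bounded open box $Q$ and every $\varepsilon>0$,
$$\mu^n\Big(|Q^{T_n}|^{-1}\sum_{x\in Q^{T_n}}\eta(x)>\rho+\varepsilon\Big)\to0 .$$
*Density at least $\rho$* is defined analogously, and *density $\rho$* means both.

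## 3 Main results

### 3.1 Convergence

**Theorem 3.1.** *Let Assumption 2.1 hold. If the laws $\mu^n$ have density at most (at least) $\rho$ at scales $T_n$, then every weak limit point of $\mu^nP_{T_n}$ is stochastically smaller (larger) than $\nu_\rho$.*

**Corollary 3.2.** *Let Assumption 2.1 hold. If the density of $\eta$ in $Q^T$ tends to $\rho$ as $T\to\infty$, for every bounded open box $Q$, then $\delta_\eta P_t\to\nu_\rho$. In particular this holds for every periodic configuration of density $\rho$.*

*Remark 3.3.* The boxes cannot be replaced by Euclidean cubes. Filling the region $|\tilde x'|\le|x_1|^{2/3}$ does not change the Euclidean density of $\eta$. It does give $\eta$ density $1$ in the sense above, so the limit becomes $\nu_1$.

### 3.2 Invariant measures

**Theorem 3.4.** *Let Assumptions 2.1 and 2.2 hold, and let $\mu$ be an extremal invariant measure. Either $\mu=\nu_\rho$ for some $\rho\in[0,1]$, or there is $\rho\in[0,\frac12)$ such that*

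1. $\nu_\rho\preceq\mu\preceq\nu_{1-\rho}$;
2. *for every $K$, the measure $\mu$ seen from $x$ converges to $\nu_\rho$ as $x_1\to-\infty$ and to $\nu_{1-\rho}$ as $x_1\to+\infty$, uniformly in $|x'|^2\le K|x_1|$.*

*Remark 3.5.* We do not prove Theorem 3.4 without Assumption 2.2. Nor do we decide which $\rho$ occur, or whether the shocks are transversally homogeneous, as conjectured in [BL05].

## 4 Entropy and $L^1$-estimates

From now on the site $x$ is labelled by $\tilde x$. In these labels the jump rates have the form (Lemma A.1)
$$p(x,y)=\mathbf 1_{y=x+e_1}+\sum_\gamma\alpha_\gamma N_\gamma(x,y).\tag{4.1}$$
Here $\gamma$ runs over closed walks of bounded length, with boundedly many through each site. The number of steps of $\gamma$ from $x$ to $y$ is $N_\gamma(x,y)$, and the $\alpha_\gamma$ are bounded real numbers.

Given a scale $T$, we use macroscopic variables: $x\in\mathbb R^d$ stands for the point $(Tx_1,\sqrt Tx')$, and $\mu_t=\mu P_{tT}$. Put $V=T^{(d+1)/2}$ and $\varepsilon_T=T^{-1/10}$. The symbol $B_s$ denotes both $[-s,s]^d$ and the corresponding set of sites.

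For finite $\Lambda$, let $H_k(\mu;\Lambda)$ be the entropy of the marginal $\mu_\Lambda$ relative to $\nu_k$, and let
$$D(\mu;\Lambda)=\sum_{\substack{\{x,y\}\subset\Lambda\\|x-y|=1}}\sum_\eta\Big(\sqrt{\mu_\Lambda(\eta^{xy})}-\sqrt{\mu_\Lambda(\eta)}\Big)^2,\qquad W(\mu,\mu';\Lambda)=\min\mathbb E\sum_{x\in\Lambda}(\eta(x)-\eta'(x))^+ .$$
The minimum is over couplings of $\mu$ and $\mu'$. By convexity, the term of each edge in $D$ increases with $\Lambda$. By gluing, $W$ satisfies the triangle inequality. We normalise
$$\mathfrak D(\mu;s)=TV^{-1}D(\mu;B_s),\qquad W_k(\mu;s)=V^{-1}W(\mu,\nu_k;B_s).$$

Let $\Delta$ be a disjoint union of cubes of side $R$, and let $\bar\mu$ be the average of $\mu_\Delta$ over the permutations of the sites within each cube. Then
$$H(\mu_\Delta\,|\,\bar\mu)\le CR^2D(\mu;\Delta).\tag{4.2}$$
For one cube this is the logarithmic Sobolev inequality of [Ya97], whose constant is uniform in the number of particles. The general case follows by tensorisation.

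The next lemma is proved in Appendix B.

**Lemma 4.1.** *For every law $\mu$, $k\in\mathcal K$, $CT^{-1/2}\le\sigma\le1$ and $t\le\sigma^2$,*
$$V^{-1}H_k(\mu_t;B_s)+\int_0^t\mathfrak D(\mu_{t'};s)\,dt'\le CV^{-1}\int_0^\infty e^{-v}H_k(\mu;B_{s+\sigma v})\,dv .$$

Since $H_{1/2}(\mu;\Lambda)\le|\Lambda|$, every law satisfies
$$\int_0^1\mathfrak D(\mu_t;s)\,dt\le C_s .\tag{4.3}$$

**Lemma 4.2.** *Let $0<g<s\le1$ and $y\le\frac12$, and let $\sigma$ be as above with $e^{-g/\sigma}\le y^{10}$. Suppose that $\zeta_0\sim\nu_k$, $\eta_0\ge\zeta_0$, and $\sum_{B_s}(\eta_0-\zeta_0)\le yV$ almost surely. Then the law $\mu_t$ of $\eta_t$ satisfies*
$$\int_0^{\sigma^2}\mathfrak D(\mu_t;s-g)\,dt\le Cy\log(1/y).$$
*Moreover, for $t\le\sigma^2$ we have $V^{-1}\sum_{B_{s-g}}(\eta_t-\zeta_t)\le y+N_t$, where $0\le N_t\le C$ and $\mathbb EN_t\le Cy^5$.*

*Proof.* On $B_s$, the Shannon entropies of $\eta_0$ and $\zeta_0$ differ by at most that of $\eta_0-\zeta_0$. Hence $H_k(\mu_0;B_s)\le CVy\log(1/y)$. For larger boxes we use $H_k\le C|\Lambda|$, and Lemma 4.1 gives the first claim.

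Let $\xi_0$ equal $\zeta_0$ on $B_s$ and $\eta_0$ elsewhere. Then $\zeta_t\le\xi_t\le\eta_t$ and $\sum_x(\eta_t-\xi_t)\le yV$. By Lemma 4.1, the entropy of $\xi_t$ on $B_{s-g}$ is at most $Cy^{10}V$. Superadditivity and Pinsker's inequality give the claim with $N_t=V^{-1}\sum_{B_{s-g}}(\xi_t-\zeta_t)$. ∎

For $T^{-1/100}\le\theta\le1$, put $R=\lceil\theta\sqrt T\rceil\ge T^{0.49}$. In microscopic variables, define
$$\phi(X)=\prod_{i=1}^dR^{-1}(1-|X_i|/R)^+,\qquad u(X)=\sum_x\phi(X-x)\eta(x).$$
The density of $\eta$ in a cube $Q$ is denoted by $u_Q$.

**Lemma 4.3.** *Let $\Delta$ be as in (4.2), and let $\psi$ be constant on each of its cubes. For $\varepsilon>0$,*
$$W(\mu,\nu_{(\psi+\varepsilon)\wedge1};\Delta)\le R^d\sum_Q\mu\big((u_Q-\psi_Q)^+\big)+|\Delta|R^{-d/2}+C\varepsilon^{-1}R^2D(\mu;\Delta).\tag{4.4}$$
*Consequently, if $k+\varepsilon\le1$ and $s'=s+C\theta$,*
$$W_{k+\varepsilon}(\mu;s)\le\int_{B_{s'}}\mu\big((u-k)^+\big)dx+C\varepsilon^{-1}\big(\theta^2\mathfrak D(\mu;s')+\varepsilon_T\big).\tag{4.5}$$

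*Proof.* In each cube, draw an independent binomial number with parameters $(R^d,\psi_Q)$. Add or remove uniformly chosen particles to reach this number. The mean number removed is at most the sum of the first two terms in (4.4). This operation maps $\bar\mu$ to $\nu_\psi$, so the image $\mu'$ of $\mu$ satisfies $H(\mu'|\nu_\psi)\le CR^2D(\mu;\Delta)$.

Now couple $\mu'$ and $\nu_{(\psi+\varepsilon)\wedge1}$ site by site. If $\pi_x$ is the conditional occupation probability under $\mu'$ given the earlier sites, the cost is
$$\sum_x\mathbb E(\pi_x-\psi(x)-\varepsilon)^+\le\varepsilon^{-1}\sum_x\mathbb E(\pi_x-\psi(x))^2\le\varepsilon^{-1}H(\mu'|\nu_\psi).$$
This proves (4.4).

For (4.5), cover $B_s$ by cubes and apply (4.4) with $\psi=k+\varepsilon/2$ and with $\varepsilon/2$ in place of $\varepsilon$. For $X\in Q$ we have $(u_Q-\psi)^+\le(u(X)-k)^++\varepsilon^{-1}|u_Q-u(X)|^2$. Integrate this over $X$ and use Lemma A.2(i). ∎

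We write $\|G\|_s^2=\mathbb E\int_{B_s}G^2dx$. The symbol $O(\varepsilon_T)$ denotes a random field whose $L^n(\mathbb P)$-norms are at most $C_n\varepsilon_T$ for every $n$, uniformly in $(t,x)$. For example, $u=k+O(\varepsilon_T)$ under $\nu_k$.

**Proposition 4.4.** *For every initial law there are random fields $U=u+O(\varepsilon_T)$, $r$ and $S$ on $[0,1]\times\mathbb R^d$ such that, almost surely,*
$$\partial_tU+\partial_1\big(f(U)+r\big)=S.\tag{4.6}$$
*The field $U$ is locally Lipschitz in $(t,x)$, and $r$ is locally Lipschitz in $x$. With $\mathfrak D=\mathfrak D(\mu_t;s+C\theta)$,*
$$\|r_t\|_s\le C(\theta\,\mathfrak D^{1/2}+\varepsilon_T),\qquad\|S_t\|_s\le C(\theta^{-1}\mathfrak D^{1/2}+\varepsilon_T).\tag{4.7}$$

*Proof.* In microscopic variables, (4.1) gives $Lu=-\partial_1J+\Sigma$, where
$$J(X)=\sum_xc_{(x,x+e_1)}\int_0^1\phi(X-x-ve_1)\,dv,$$
$$\Sigma(X)=\sum_\gamma\alpha_\gamma\sum_{e=(x,y)\in\gamma}\big(\phi(X-y)-\phi(X-x)\big)\big(c_e-c_{e(\gamma)}\big).$$
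Here $e(\gamma)$ is the first step of $\gamma$. We may subtract $c_{e(\gamma)}$ because the increments of $\phi$ along $\gamma$ sum to zero.

The martingale part $M$ of $u(X)$ has jumps of size at most $CR^{-d-1}$, at total rate at most $CR^d$. Since $TR^{-d-2}\le T^{-0.96}$, the Burkholder inequalities give $M=O(\varepsilon_T)$. Put $U=u-M$, $\ell=T^{3/4}$, and
$$S=\frac T\ell\int_0^\ell\Sigma(X-ve_1)\,dv,\qquad r=J-f(U)-\int_0^\ell\Big(1-\frac v\ell\Big)\Sigma(X-ve_1)\,dv.$$
Integration by parts in $v$ gives (4.6).

Apply Lemma A.2(ii) to $\Sigma$ with $(b,N)=(CR^{-d-1},CR^d)$, and to $S/T$ with $(b,N)=(CR^{-d}/\ell,\ C\ell R^{d-1})$. Integrating over $X$, we obtain
$$\|\Sigma\|_{s+\theta}^2\le CR^{-2}(\mathfrak D/T+R^{-d}),\qquad\|S\|_s^2\le CT^2R^{-2}(\mathfrak D/T+\ell^{-1}R^{1-d}).$$
Lemma A.2(i) gives $\|J-f(u)\|_s^2\le C(\theta^2\mathfrak D+R^{-d}\log R)$. Since $d\ge2$ and $R\ge T^{0.49}$, these bounds imply (4.7). ∎

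## 5 Proofs of convergence

### 5.1 Small perturbations of equilibrium

We write $\mu\in\mathcal A_T(k,s,y,q)$ if $\eta\sim\mu$ and $\zeta\sim\nu_k$ can be coupled so that
$$\mathbb P\Big(\sum_{B_s}(\eta-\zeta)^+\le yV\Big)\ge1-q.$$
Put $\beta=1/(18(d+1))$. The next lemma is the particle version of the computation in the introduction.

**Lemma 5.1.** *There is $y_*>0$ with the following property. Let $T^{-1/20}\le y\le y_*$, $s\in[\frac12,1]$, $k,k+y^\beta\in\mathcal K$, and $\frac12y^{3\beta}\le t\le y^{3\beta}$. Then*
$$\mu\in\mathcal A_T(k,s,y,q)\quad\Longrightarrow\quad\mu_t\in\mathcal A_T(k+y^\beta,\ s-y^\beta,\ y^{1+\beta},\ q+y^\beta).$$

*Proof.* Step 1: Take a coupling as in the definition. Replace $\eta_0$ by $\eta_0\vee\zeta_0$ on the good event and by $\zeta_0$ on its complement. The new process dominates the old one with probability at least $1-q$. We may therefore assume that $q=0$ and $\eta_0\ge\zeta_0$.

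Put $\varepsilon=y^\beta/2$, $g=y^\beta/8$, $\sigma^2=y^{3\beta}$ and $\theta=y^{9\beta}$. Then $\theta^{d+1}=\sqrt y$, $\theta\ge T^{-1/100}$ and $\varepsilon_T\le y^2$. Add independent particles to $\zeta_0$ to obtain $\zeta_0'\sim\nu_{k+\varepsilon}$, and let $\eta_0'=\eta_0\vee\zeta_0'$. Run all four configurations with the same clocks. Lemma 4.2 applies to both $(\eta,\zeta)$ and $(\eta',\zeta')$.

Fields belonging to $\eta'$ carry a prime, and all norms and integrals below are taken on $B_{s-2g}$. For both processes, the average of $\mathfrak D(\cdot\,;s-g)$ over $[0,t]$ is at most $y^{1-4\beta}$. By (4.7),
$$\frac1t\int_0^t\big(\|r\|+\|r'\|\big)\le C\theta y^{\frac12-2\beta},\qquad\frac1t\int_0^t\big(\|S\|+\|S'\|\big)\le C\theta^{-1}y^{\frac12-2\beta}.\tag{5.1}$$

Let $w=U-k$ and $w'=U'-k-\varepsilon$. Up to $O(\varepsilon_T)$, these are the mollifications of $\eta-\zeta\ge0$ and $\eta'-\zeta'\ge0$. Since $\phi$ has transverse width $\theta$, Lemma 4.2 gives
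$$\|w\|\le C\sqrt y,\qquad\Big\|\int|w|\,dx_1\Big\|\le C\theta^{1-d}y=C\theta^2\sqrt y,\tag{5.2}$$
and the same bounds for $w'$.

Step 2: Let $\chi(x_1)$ be a cutoff which equals $1$ for $|x_1|\le s-3g$, vanishes for $|x_1|\ge s-2g$, and satisfies $|\partial_1\chi|\le C/g$. Put
$$\mathcal Q=\int\!\!\iint_{x_1<z_1}(\chi w)(x_1,x')\,(\chi w')(z_1,x')\,dx_1\,dz_1\,dx'.$$
The fluxes of $w$ and $w'$ are $w(1-U-k)+r$ and $w'(1-U'-k-\varepsilon)+r'$. Integrating by parts in (4.6), we find
$$\frac{d}{dt}\mathcal Q=-\int\chi^2ww'(U'-U+\varepsilon)\,dx+\mathcal E.$$
The remainder $\mathcal E$ consists of $\int\chi^2(wr'-rw')$, the two terms containing $S$ or $S'$, and the two terms containing $\partial_1\chi$. By (5.2) and Cauchy–Schwarz,
$$\mathbb E|\mathcal E|\le C\sqrt y\,(\|r\|+\|r'\|)+C\theta^2\sqrt y\,\Big(\|S\|+\|S'\|+g^{-1}\big(\theta^2\sqrt y+\|r\|+\|r'\|\big)\Big).$$
By (5.1), the time average of this bound is at most $C\theta y^{1-3\beta}$. Also $\mathbb E|\mathcal Q|\le C\theta^4y$.

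Up to $O(\varepsilon_T)$ we have $U'\ge U$, $w\ge0$ and $w'\ge(w-\varepsilon)^+$. Hence
$$ww'(U'-U+\varepsilon)\ge\varepsilon^2(u-k-\varepsilon)^++O(\varepsilon_T).$$
Integrating in time gives
$$\frac1t\int_0^t\mathbb E\int_{B_{s-3g}}(u-k-\varepsilon)^+\le C\varepsilon^{-2}\theta y^{1-3\beta}\le Cy^{1+4\beta}.$$

Step 3: By (4.5), there is $t'\le t$ with $W_{k+2\varepsilon}(\mu_{t'};s-4g)\le Cy^{1+4\beta}$. Markov's inequality gives
$$\mu_{t'}\in\mathcal A_T(k+y^\beta,\ s-4g,\ y^{1+2\beta},\ Cy^{2\beta}).$$
Repeat the reduction of Step 1 and apply Lemma 4.2 on $[t',t]$, with $y^{1+2\beta}$ in place of $y$. This yields
$$\mu_t\in\mathcal A_T(k+y^\beta,\ s-5g,\ 2y^{1+2\beta},\ Cy^{2\beta}),$$
which implies the claim for small $y_*$. ∎

**Proposition 5.2.** *Let $k\in(0,1)$ and $t_n\to\infty$. Suppose that $W_k(\mu^n;K)\to0$ at scales $t_n$, for every $K$. Then every limit point of $\mu^nP_{t_n}$ is stochastically smaller than $\nu_k$.*

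*Proof.* Step 1: We first descend to a bounded scale. Fix a small $y_0$ and a large $T_*\ge y_0^{-20}$. Put
$$T_0=y_0^{-3\beta}t_n,\qquad T_j=4^{-j}T_0,\qquad y_j=\max(2^{-j}y_0,\ T_j^{-1/20}),\qquad\Theta_j=y_j^{3\beta}T_j .$$
Let $J$ be the last index with $T_J\ge T_*$. For $j\le J$ we have $y_j\le y_0$ and $\Theta_{j+1}\le\Theta_j/2$. Moreover $\Theta_0=t_n$ and $\sum_{j\le J}y_j^\beta\le Cy_0^\beta$. For small $y$,
$$\mathcal A_T(k,\tfrac12,y^{1+\beta},q)\subset\mathcal A_{T/4}(k,1,y/2,q).$$

Apply Lemma 5.1 successively at the scales $T_j$, for the microscopic time $\Theta_j-\Theta_{j+1}$ if $j<J$ and $\Theta_J$ if $j=J$. With $T'=T_{J+1}\in[T_*/4,T_*)$, we obtain for any law $\lambda$
$$\lambda\in\mathcal A_{T_0}(k,1,y_0,y_0)\quad\Longrightarrow\quad\lambda P_{t_n}\in\mathcal A_{T'}(k+Cy_0^\beta,\ 1,\ y_0,\ Cy_0^\beta).\tag{5.3}$$

Step 2: We now pass from this average to a single site, using the translations of the original lattice. Let $Z$ be the finite set $B_1$ at scale $T_*$. For $z\in Z$, the translate of $\mu^n$ by $z$ also satisfies the hypothesis. Glue optimal couplings of these translates $\eta^z$ along one configuration $\zeta\sim\nu_k$. Since $Z$ does not depend on $n$, the law of $\bar\eta=\max_{z\in Z}\eta^z$ lies in $\mathcal A_{T_0}(k,1,y_0,y_0)$ for large $n$.

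Let $F$ be an increasing local function with values in $[0,1]$, and let $F_z$ be its translate by $z$. By monotonicity and translation invariance,
$$\mu^nP_{t_n}(F)\le\mathbb E\,P_{t_n}F_z(\bar\eta)\qquad\text{for every }z\in Z .$$
Average over $z$ in $B_{1/2}$ at scale $T'$. If $T_*$ is large compared with the support of $F$, then (5.3) gives
$$\limsup_n\mu^nP_{t_n}(F)\le\nu_{k+Cy_0^\beta}(F)+C_Fy_0^\beta .$$
Let $y_0\to0$. ∎

### 5.2 The initial layer

**Proposition 5.3.** *If the laws $\mu^n$ have density at most $\rho$ and $\rho<k<1$, then*
$$e:=\lim_{\tau\downarrow0}\ \liminf_n\ \inf_{t\le\tau}W_k(\mu^n_t;1)=0 .$$

*Proof.* Step 1: Add particles in the cells of a slowly refining grid until each cell has density at least $\rho$. This can only increase $e$, so we may assume that the density is exactly $\rho$.

Choose a subsequence and times $s_n\to0$ with $W_k(\mu^n_{s_n};1)\to e$. Test (4.6) against smooth functions and use (4.3), first with $\theta$ fixed and then letting $\theta\to0$. This shows that the laws $\mu^n_{s_n}$ still have density $\rho$. Restart the clock at $s_n$. Let $(\eta_0,\zeta_0)$ be an optimal coupling with $\nu_k$, and let $\eta_0'=\eta_0\vee\zeta_0$.

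Below, $o(1)$ refers to the limit $n\to\infty$ followed by $\tau\to0$. Let $\mathfrak D_t$ be the sum of $\mathfrak D(\cdot\,;3)$ over the laws of $\eta_t$ and $\eta'_t$. By (4.3), along a subsequence $\mathfrak D_t\,dt$ converges weakly to a finite measure on $[0,1]$. The mass of this measure on $(0,\tau]$ tends to zero with $\tau$. Applying Cauchy–Schwarz on $[0,\delta]$ and on $[\delta,\tau]$, and letting $\delta\to0$, we get $\tau^{-1/2}\int_0^\tau\mathfrak D_t^{1/2}dt=o(1)$.

Choose $\theta=\sqrt\tau$ and take norms on $B_2$. Then (4.7) gives
$$\frac1\tau\int_0^\tau\big(\|r\|+\|r'\|\big)+\int_0^\tau\big(\|S\|+\|S'\|\big)=o(1).\tag{5.4}$$

Step 2: Put $w=U-\rho$, $w'=U'-k$ and $\kappa=k-\rho$. Test the equation for $U'$ against smooth approximations of $\mathbf 1_{B_1}$. Uniformly in $t\le\tau$, this gives
$$\mathbb E\int_{B_1}w'_t=e+o(1).\tag{5.5}$$
On the other hand, $W_k\le W_{k+\varepsilon}+C\varepsilon$. Optimising (4.5) over $\varepsilon$ and using the definition of $e$, we get
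$$e\le\mathbb E\int_{B_1}(U_t-k)^++C\theta\mathfrak D_t^{1/2}+o(1).$$
Since $U'\ge U\vee k$ up to $O(\varepsilon_T)$, it follows that
$$\frac1\tau\int_0^\tau\mathbb E\int_{B_1}|U'-U\vee k|=o(1).\tag{5.6}$$

Step 3: Pass to the frame moving at speed $1-2\rho$. There
$$\partial_tw+\partial_1(r-w^2)=S,\qquad\partial_tw'+\partial_1(j'+r')=S',\qquad j'=-w'(w+U'-U+\kappa).$$
Define the weight
$$h_t=h_0+\int_0^t(w^2-r)\,dt',\qquad h_0(x)=\int_{-1}^{x_1}w_0(z,x')\,dz .$$
Then $\partial_1h=w-\int_0^tS$. Take norms on $B_1$ in the moving frame. Because the initial density is $\rho$, we have $\|h_0\|\to0$ as $n\to\infty$ for fixed $\tau$. By (5.4), for $t\le\tau$,
$$\|h_t\|\le\tau(C+o(1)),\qquad\|h_t^-\|=\tau\,o(1).$$

Let $0\le\chi\le1$ be smooth with support in the interior of $B_1$, and put $\mathcal Q=\int\chi hw'$. Then
$$\frac{d}{dt}\mathcal Q=\int\chi w'(w^2-r)+\int\chi(j'+r')\Big(w-\int_0^tS\Big)+\int\partial_1\chi\,h\,(j'+r')+\int\chi hS'.$$
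The main part of the right-hand side is $-\int\chi ww'(U'-U+\kappa)$. By (5.4), all other terms contribute $\tau\,o(1)$ after taking expectations and integrating over $[0,\tau]$. Also $\mathbb E\mathcal Q_0=\tau\,o(1)$, and $\mathbb E\mathcal Q_\tau\ge-\tau\,o(1)$ because $w'\ge0$ up to $O(\varepsilon_T)$. Thus
$$\frac1\tau\int_0^\tau\mathbb E\int\chi\,ww'(U'-U+\kappa)\le o(1).$$
If $U'=U\vee k$, then $ww'(U'-U+\kappa)\ge\kappa^2w'$. In general this holds up to $C|U'-U\vee k|+O(\varepsilon_T)$. By (5.6), the time average of $\mathbb E\int\chi w'$ is therefore $o(1)$. Letting $\chi\uparrow\mathbf 1_{B_1}$ and comparing with (5.5) gives $e=0$. ∎

### 5.3 Proof of Theorem 3.1

By symmetry it suffices to treat density at most $\rho$, with $\rho<1$. Fix $k\in(\rho,1)$ and a subsequence along which $\mu^nP_{T_n}$ converges.

Apply Proposition 5.3 at the scales $K^2T_n$, for $K=1,2,\dots$. A diagonal argument gives a further subsequence and microscopic times $s_n=o(T_n)$ such that $W_k(\mu^nP_{s_n};K)\to0$ for every $K$. Proposition 5.2, with $t_n=T_n-s_n$, shows that the limit is stochastically smaller than $\nu_k$. Let $k\downarrow\rho$. Corollary 3.2 is the case $\mu^n=\delta_\eta$. ∎

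## 6 Proofs for invariant measures

Assumption 2.2 holds throughout this section.

### 6.1 Weighted contraction

In this setting the weighted contraction of [DGT19] has an exact analogue.

**Lemma 6.1.** *For sites $x$, let $\varpi(x)=\exp\big(-(1+x_1^2/T^2+|x'|^2/T)^{1/2}\big)$. Two copies of the process can be coupled so that, in macroscopic time,*
$$\mathbb E\sum_x\varpi\,(\eta_t-\xi_t)^+\le e^{Ct}\,\mathbb E\sum_x\varpi\,(\eta_0-\xi_0)^+ .$$

*Proof.* For each unordered pair $\{x,x+z\}$ with $z\notin\mathbb Ze_1$, exchange the contents of the two sites in both copies at rate $p(z)$. Use common clocks for the remaining jumps. No discrepancy is created.

Under the exchanges, a discrepancy performs a symmetric random walk whose generator maps $\varpi$ to at most $C\varpi/T$. The other jumps occur at bounded rate. Each either removes the discrepancy or moves it a bounded distance along $e_1$, which changes $\varpi$ by at most $C\varpi/T$. Gronwall's inequality concludes the proof. ∎

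Take $\theta=T^{-1/100}$. Let $\Delta'=\frac12\sum_zp(z)(z'\cdot\nabla')^2$, which is elliptic on $\mathbb R^{d-1}$ by Assumption 2.1. For smooth $\varphi(t,x)$ of Schwartz class in $x$, uniformly in the initial law,
$$\Big[\mathbb E\int\varphi u\Big]_0^{t_0}=\int_0^{t_0}\mathbb E\int\Big(u\,(\partial_t+\Delta')\varphi+f(u)\,\partial_1\varphi\Big)+o(1)\qquad(T\to\infty).\tag{6.1}$$
Indeed, the symmetric jumps act linearly on $\sum\varphi\eta$, and Taylor's formula produces $\Delta'$. The axial jumps produce $\sum_jjp(je_1)c_{(x,x+je_1)}\partial_1\varphi$. Lemma A.2(i) and (4.3) replace each $c_{(x,x+je_1)}$ by $f(u)$, and $\sum_jjp(je_1)=1$.

For two sequences of laws at scales $T_n$, write $\mu^n\rhd\lambda^n$ if there are $q>0$ and laws $\tilde\mu^n\le\mu^n/q$ such that
$$W(\lambda^n,\tilde\mu^n;B_K)=o(V)\quad\text{for every }K.$$
This relation is transitive, since reweighting a coupling by a bounded density multiplies its cost by at most a constant. By Lemma 6.1, it is preserved by the evolution over bounded macroscopic times.

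Given $a\in[0,1)$, let $\nu[Q,k]$ be the product measure with density $k$ on $Q^T$ and $a$ elsewhere.

**Lemma 6.2.** *Let $\mu^n\succeq\nu_a$, and let $G$ be a bounded open box in which the mean density of $\mu^n$ has lower limit greater than $a$. Then, along a subsequence, there are bounded times $t_n$, a level $k>a$ and an open box $Q\subset G$ such that $\mu^n_{t_n}\rhd\nu[Q,k]$.*

*Proof.* Step 1: Along a subsequence, the rescaled empirical measures converge in law to a random density $\bar u$. Apply Fubini's theorem and Lebesgue's differentiation theorem for parabolic boxes. This gives $z\in G$, $k_1\in(a,1)$ and $q_1>0$ such that, with probability greater than $q_1$, $z$ is a Lebesgue point of $\bar u$ and $\bar u(z)>k_1$. Take $z$ as the origin.

For each $j$ there is then $\lambda_j\le1/j$ such that the following event has probability greater than $q_1$ for large $n$: at scale $\lambda_jT_n$, every cell of the grid of mesh $1/j$ in $B_j$ has density greater than $k_1$. Let $\mu^{n,j}$ be $\mu^n$ conditioned on this event. If $n_j$ grows fast enough, the laws $\mu^{n_j,j}$ have density at least $k_1$ at scales $\lambda_jT_{n_j}$.

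Fix $k_2\in(a,k_1)$ and a small $y_0$. There are arbitrarily large $j$ such that, for infinitely many $n$ and some $t\le1$, the law of the holes under $\mu_t^{n,j}$ lies in $\mathcal A_{\lambda_jT_n}(1-k_2,1,y_0,y_0)$. Otherwise a diagonal sequence would contradict Proposition 5.3 for holes. Fix such a $j$, large enough that $B_1$ at scale $\lambda_jT_n$ lies in $G^{T_n}$, and work at this scale.

Step 2: Apply Lemma 5.1 for holes repeatedly, with $y_{i+1}=y_i^{1+\beta}$, a number of times that tends to infinity slowly with $n$. The total losses in level, radius and probability are at most $Cy_0^\beta$. So at a bounded time the process can be coupled with $\zeta\sim\nu_k$, for a fixed $k>a$, in such a way that
$$\sum_{B_{1/2}}(\zeta-\eta)^+\le y'_nV$$
on an event of probability at least $\frac12$. Here $y'_n\to0$ as slowly as we wish. Condition on this event as well.

By Lemma 4.2 for holes, with $g=\frac14$ and $\sigma=y_n'$, the mean of $\sum_{B_{1/4}}(\zeta-\eta)^+$ remains $o(V)$ for a further time $(y_n')^2$. By (4.3), this interval contains a time at which the conditioned law $\tilde\mu^n$ satisfies $\theta^2\mathfrak D(\tilde\mu^n;K)\to0$ for every $K$.

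The conditioning has probability bounded below, so it does not affect the laws of large numbers for $\zeta$ and for $\nu_a$. Hence, on cubes of side $R$, the mean deficit of the density below $a$ is $o(1)$ everywhere, and the mean deficit below $k$ is $o(1)$ on average over $B_{1/4}$. Inequality (4.4) for holes, followed by $\varepsilon\to0$, proves the claim with $Q$ the interior of $B_{1/4}$. ∎

### 6.2 Proof of Theorem 3.4

Let $\mu$ be an extremal invariant measure, and put
$$a=\max\{\rho:\nu_\rho\preceq\mu\},\qquad b=\min\{\rho:\mu\preceq\nu_\rho\}.$$
The next result is a strong maximum principle.

**Proposition 6.3.** *If $a<\frac12$, then for every bounded open box $G\subset\{x_1<0\}$, the mean density of $\mu$ in $G^T$ tends to $a$.*

*Proof.* Step 1: Suppose that this fails along some sequence of scales. By invariance and Lemma 6.2, we have $\mu\rhd\nu[Q_0,k_0]$ with $Q_0\subset G$ and $k_0>a$. Choose an open box $Q$, with centre $z$, and $\delta>0$ such that $Q+v\subset Q_0$ for all $v\in G'=(-\delta,\delta)^d$.

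Put $t_0=-z_1/(1-2a)>0$ and
$$\varphi(t,x)=\varphi_1\big(x_1+(1-2a)(t_0-t)\big)\,\varphi_2(t,x'),\qquad(\partial_t+\Delta')\varphi_2=0 .$$
We choose $\varphi(t_0,\cdot)$ non-negative, supported in $G'$ and positive at the origin. Then $\varphi_2(0,\cdot)>0$ everywhere, so $\int_Q\varphi(0,\cdot)>0$.

Start the process from $\nu[Q,a+\omega]$, where $0<\omega\le k_0-a$. By comparison, $0\le u-a\le\omega$ up to $O(\varepsilon_T)$. Thus (6.1) gives
$$\mathbb E\int\varphi(t_0)(u_{t_0}-a)=\omega\int_Q\varphi(0)-\int_0^{t_0}\mathbb E\int(u-a)^2\partial_1\varphi+o(1)\ge c\omega-C\omega^2+o(1).$$
For small $\omega$, Lemma 6.2 therefore applies in $G'$. At suitable bounded times, the evolution of $\nu[Q,a+\omega]$ is $\rhd\,\nu[Q',k']$, where $Q'\subset G'$ and $k'>a$.

Let $-v$ be the centre of $Q'$. We have $\mu\rhd\nu[Q+v,a+\omega]$. Translating the preceding relation by $v$ and using the invariance of $\mu$, we obtain
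$$\mu\rhd\nu[Q'+v,k'],\qquad 0\in Q'+v .$$

Step 2: The corresponding laws $\tilde\mu^n\le\mu/q$ have density at least $k'$ at scales $\lambda_nT_n$, if $\lambda_n\to0$ slowly. Since $\tilde\mu^nP_t\le\mu/q$ for all $t$, Theorem 3.1 gives
$$\mu(F)\ge q\,\nu_{k'}(F)\quad\text{for every increasing continuous }F\ge0 .$$
For an increasing local function $F_0$, apply this to $F=\big(t^{-1}\int_0^tP_sF_0\,ds-\mu(F_0)\big)^+$. Extremality implies ergodicity, so $\mu(F)\to0$ as $t\to\infty$. On the other hand, $\nu_{k'}(F)\ge\nu_{k'}(F_0)-\mu(F_0)$. Hence $\nu_{k'}\preceq\mu$, which contradicts the definition of $a$. ∎

*Proof of Theorem 3.4.* If $a=b$, then $\mu=\nu_a$. Suppose that $a<b$. By the particle–hole symmetry we may assume $a<\frac12$.

Along a sequence $T\to\infty$, let $\bar u$ and $\bar f$ be weak-$*$ limits of $\mu(u(x))$ and $\mu(f(u(x)))$. By (6.1) and invariance,
$$\partial_1\bar f=\Delta'\bar u .\tag{6.2}$$
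Since $\mu\succeq\nu_a$, Proposition 6.3 shows that $u\to a$ in mean, locally on $\{x_1<0\}$. So $\bar u=a$ and $\bar f=f(a)$ there.

Suppose that $b\le\frac12$. Then $\bar f-f(a)\ge(\frac12-a)(\bar u-a)\ge0$. By (6.2), the function
$$\Phi(x_1)=\int e^{-\sqrt{1+|x'|^2}}\,\big(\bar f-f(a)\big)\,dx'$$
satisfies $\Phi'\le C\Phi$. It vanishes for $x_1<0$, hence everywhere. Thus $\mu$ has density $a$ along the sequence, and Theorem 3.1 gives $\mu=\nu_a$, a contradiction.

Therefore $b>\frac12$. Proposition 6.3 for holes gives $\bar u=b$ and $\bar f=f(b)$ on $\{x_1>0\}$. Now (6.2) forces $f(a)=f(b)$, that is, $b=1-a$. This proves the first assertion with $\rho=a$.

Finally, let $x^n_1\to-\infty$ with $|(x^n)'|^2\le K|x^n_1|$. The measure $\mu$ seen from $x^n$ is invariant. By Proposition 6.3, it has density $a$ at scales $\lambda_n|x_1^n|$, if $\lambda_n\to0$ slowly. By Theorem 3.1 it converges to $\nu_a$. The case $x_1^n\to+\infty$ is symmetric. ∎

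## Appendix A

**Lemma A.1.** *The decomposition (4.1) holds.*

*Proof.* Work in the original labels. Call two kernels equivalent if their difference has the form of the sum in (4.1). An edge is equivalent to minus its reversal, and to any nearest neighbour path of bounded length with the same endpoints. Hence $p$ is equivalent to the kernel with weight $m_i$ on every edge $(x,x+e_i)$.

The first term in (4.1) consists of the jumps from $x$ to $x+(1,\lfloor(x_1+1)m'\rfloor-\lfloor x_1m'\rfloor)$. Replace each by a path that begins with a step along $e_1$. This gives weight $1$ on $(x,x+e_1)$ and, for $i\ge2$, weight $\lfloor x_1m_i\rfloor-\lfloor(x_1-1)m_i\rfloor$ on $(x,x+e_i)$.

The difference of the two kernels is $\{x_1m_i\}-\{(x_1-1)m_i\}$ on $(x,x+e_i)$, where braces denote fractional parts. Up to reversals, this is the sum of the squares $x\to x+e_i\to x+e_i+e_1\to x+e_1\to x$ with coefficients $\{x_1m_i\}$. ∎

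**Lemma A.2.** *Let $\mu$ be any law.*

(i) *Fix $z\ne0$. Let $J=\sum_xb_xc_{(x,x+z)}$, where $0\le b_x\le CR^{-d}$, $\sum b_x=1$, and $b$ is supported within distance $CR$ of $X$. Let $Q\ni X$ be a cube of side $R$. If $Q^*$ is a cube of side at most $C'R$ containing all sites involved, then*
$$\mu\big(|J-f(u(X))|^2+|u_Q-u(X)|^2\big)\le CR^{-d}\big(R^2D(\mu;Q^*)+\log R\big).$$

(ii) *Let $A_1,\dots,A_N$ be sets of bounded diameter and bounded overlap. Let $\pi_j$ permute $A_j$, let $h_j$ depend only on $A_j$, and suppose $|h_j|\le1$ and $|b_j|\le b$. Then $G=\sum_jb_j(h_j-h_j\circ\pi_j)$ satisfies*
$$\mu(G^2)\le Cb^2N\big(D(\mu;\Lambda)+1\big),$$
*where $\Lambda$ is a sufficiently large bounded neighbourhood of $\bigcup_jA_j$.*

*Proof.* (i) Let $\rho=u_{Q^*}$, and let $G$ be one of $J-f(\rho)$, $u(X)-\rho$ and $u_Q-\rho$. For fixed $\rho$, the bounded differences inequality gives $\nu_\rho(e^{cR^dG^2})\le2$. The uniform law on configurations of density $\rho$ in $Q^*$ is at most $(|Q^*|+1)\nu_\rho$. Therefore $\bar\mu(e^{cR^dG^2})\le CR^d$. The entropy inequality and (4.2) give the claim.

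(ii) Let $\delta_j$ be the Hellinger distance between $\mu_\Lambda$ and its image under $\pi_j$. Writing $\pi_j$ as a bounded product of nearest neighbour transpositions gives $\sum_j\delta_j^2\le CD(\mu;\Lambda)$. Since $|G\circ\pi_j-G|\le Cb$,
$$\big|\mu\big((h_j-h_j\circ\pi_j)G\big)\big|\le\big|\mu(h_jG)-\mu\big((h_jG)\circ\pi_j\big)\big|+Cb\le C\delta_j\,\mu(G^2)^{1/2}+Cb .$$
Multiply by $b$, sum over $j$, and apply the Cauchy–Schwarz and Young inequalities. ∎

## Appendix B

*Proof of Lemma 4.1.* We use microscopic time and write $\nu=\nu_k$ and $\|\cdot\|=\|\cdot\|_{L^2(\nu)}$. Replacing $\mu$ by $(1-\epsilon)\mu+\epsilon\nu$ and letting $\epsilon\to0$ at the end, we may assume that all marginal densities are bounded below.

Step 1: Let $\Lambda=B_s$, and let $g$ be the density of the current marginal on $\Lambda$. For $e=(x,y)$, put $g^e(\eta)=g(\eta^{xy})$ and $a_e=\|\sqrt{g^e}-\sqrt g\|$. Since $\nu(Lg)=0$,
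$$\frac d{dt}H_k(\mu;\Lambda)=\sum_ep(e)\Phi_e,\qquad\Phi_e=\mu\big(c_e\log(g^e/g)\big)-\nu\big(c_e(g^e-g)\big).$$
For $e\subset\Lambda$, the inequality $\log v\le2(\sqrt v-1)$ gives $\Phi_e\le-a_e^2/2$. It remains to estimate the *crossing* pairs, which have exactly one endpoint in $\Lambda$.

For a set $A$ of bounded diameter, let $g_A$ be the density on $\Lambda\cup A$. Let $\underline g_A$ be its minimum over all permutations of $A$. Put
$$\delta_A=\|\sqrt{g_A}-\sqrt{\underline g_A}\|,\qquad I_A=H_k(\mu;\Lambda\cup A)-H_k(\mu;\Lambda)\ge\|\sqrt{g_A}-\sqrt g\|^2 .$$
We have $g_A\le Cg$. For $e\subset A$, it follows that $\underline g_A\le C(g\wedge g^e)$. Moreover $a_e\le C(\delta_A+I_A^{1/2})$, and $a_e\le C\delta_A$ if also $e\subset\Lambda$. For $e\subset A$ define
$$\Psi_e^A=\nu\Big(c_e\big[\underline g_A\log(g^e/g)-g^e+g\big]\Big)=\nu\Big((\underline g_A\log g-g)\,(\eta(y)-\eta(x))\Big).$$
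The second expression shows that $\Psi^A$ sums to zero along every closed walk in $A$. Write $\Psi_e$ for $\Psi_e^{\{x,y\}}$.

Step 2: We claim that, for $e\subset A$,
$$|\Psi_e^A|\le Ca_e(\delta_A+I_A^{1/2}),\qquad|\Psi_e-\Psi^A_e|\le Ca_e\delta_A,\qquad\Phi_e\le\Psi_e+Ca_e\delta_{\{x,y\}}.\tag{B.1}$$
Put $n=g\wedge g^e$. If $0\le G'\le G\le Cn$, then
$$(G-G')\,|\log(g^e/g)|\le C(\sqrt G-\sqrt{G'})\,|\sqrt{g^e}-\sqrt g|.\tag{B.2}$$
Also $|n\log(g^e/g)-g^e+g|\le C(\sqrt{g^e}-\sqrt g)^2$. Replacing $\underline g_A$ by $n$ with the help of (B.2) proves the first bound.

For the second bound, take $G=\underline g_{\{x,y\}}$, and let $G'$ be the conditional expectation of $\underline g_A$ given the sites of $\Lambda\cup\{x,y\}$. Then $G'\le G\le g_{\{x,y\}}$, and $\|\sqrt G-\sqrt{G'}\|\le\delta_A$ by convexity. Apply (B.2).

For the third bound, note that $\Phi_e-\Psi_e=\nu\big(c_e(g_{\{x,y\}}-\underline g_{\{x,y\}})\log(g^e/g)\big)$. Use $\log v\le2(\sqrt v-1)$ and $g_{\{x,y\}}\le Cg$.

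Step 3: By (B.1), we may replace $\Phi_e$ by $\Psi_e$ in the sum over crossing pairs, and then insert (4.1).

Let $\gamma$ be a closed walk with a crossing step, and let $A$ be its set of sites. The sum of $\Psi^A_e$ over $\gamma$ vanishes, and steps outside $\Lambda$ contribute zero. By (B.1), the sum of $\Psi_e$ over the crossing steps of $\gamma$ is therefore at most $C\delta_A(\delta_A+I_A^{1/2})$ in absolute value.

The first term of (4.1) crosses only the two faces orthogonal to $e_1$. Each such pair $A$ contributes at most $C(\delta_A^2+I_A)$, and its outer endpoint lies in $B_{s+1/T}$.

Write $H(s)=H_k(\mu;B_s)$ and $D(s)=D(\mu;B_s)$, and let $h=C_0/\sqrt T$ with $C_0$ large. Three estimates hold.

* The sets $A$ that occur have bounded overlap. Conditional superadditivity of entropy gives $\sum I_A\le C(H(s+h)-H(s))$. For the pairs on the two faces, the same holds with $1/T$ in place of $h$.
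* Decomposing permutations into nearest neighbour transpositions gives $\sum\delta_A^2\le C(D(s+h)-D(s-h))$.
* By Assumption 2.1, $\sum_{e\subset\Lambda}p(e)a_e^2\ge cD(s-h)$.

Hence, for any $M\ge1$,
$$\partial_tH(s)\le-cD(s-h)+CM\big(D(s+h)-D(s-h)\big)+\frac CM\big(H(s+h)-H(s)\big)+C\big(H(s+\tfrac1T)-H(s)\big).$$

Step 4: Integrate this over $s\ge s_0+h$ against $\sigma^{-1}e^{-(s-s_0-h)/\sigma}ds$, and let $\mathcal H$ be the resulting average of $H$. For a non-negative function, an increment of size $h'\le2\sigma$ has average at most $Ch'/\sigma$ times the average of the function. Choose $M=c'\sigma/h\ge1$ with $c'$ small. The second term is then absorbed by the first, and we obtain
$$\frac{d}{dt}\mathcal H\le-\frac c2D(s_0)+\frac{C}{\sigma^2T}\,\mathcal H .$$
Since $\mathcal H\ge H(s_0)$ and $h\le\sigma$, Gronwall's inequality on $[0,\sigma^2T]$ completes the proof. ∎
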